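\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}

\title{Sharpness of the phase transition for activated random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study activated random walk on $\Z^d$, in every dimension and at every sleep rate, started from an i.i.d.\ configuration of any subcritical density. For light-tailed initial laws, we show that the odometer at a site is determined by the randomness within distance $n$, except with probability exponentially small in $n$. Hence, throughout the absorbing phase, the range of an avalanche has an exponential tail, correlations decay exponentially, and local statistics are smooth in the density. We also find the order of the odometer's tail in every dimension. For general initial laws, we show that the expected odometer is finite exactly when the law has a moment of order $1+2/d$.
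\end{abstract}

\maketitle

\section{Introduction}

Activated random walk (ARW) is a conservative particle system that serves as a main test case for the theory of self-organized criticality \cite{DRS,Rolla}. Particles on $\Z^d$ are either active or asleep. An active particle jumps to a uniformly chosen neighbor at rate $1$. If no other particle shares its site, it also falls asleep at rate $\lambda\in(0,\infty)$, and it then stays put until another particle lands on it. The \emph{odometer} $u(x)$ is the total number of jumps ever made from $x$.

Rolla, Sidoravicius, and Zindy \cite{RSZ} proved that there is a critical density $\rho_c=\rho_c(d,\lambda)$ with the following property. For every ergodic initial configuration of active particles with mean $\rho$, the odometer is a.s.\ finite if $\rho<\rho_c$ and a.s.\ infinite if $\rho>\rho_c$. It is known that $\lambda/(1+\lambda)\le\rho_c<1$ \cite{StT,AFG}.

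In the physical picture of the model, long-range correlations appear only at $\rho_c$, and below $\rho_c$ a disturbance dies out within a finite correlation length. For percolation, the corresponding statement is the sharpness theorem of Menshikov \cite{Men} and of Aizenman and Barsky \cite{AB}. For ARW, the definition of $\rho_c$ gives no such information. It leaves room for a second transition inside the absorbing phase, beyond which the system still fixates but one more particle can set off an infinite avalanche.

Much has been learned recently in dimension one. There, $\rho_c$ is the density chosen by the driven-dissipative system \cite{HJJ,Forien}, avalanches in that system are heavy-tailed \cite{JJM}, and supercritical sleeping configurations are explosive \cite{FHJMRR}. Two results give tail bounds below criticality. Sidoravicius and Teixeira \cite{SiT} bounded the tail of the odometer by $\exp(-c(\log n)^2)$ in all dimensions, at sufficiently low density. Johnson and Richey \cite{JR} showed that on $\Z$, with Bernoulli initial conditions, the tail is $\exp(-\Theta(\sqrt n))$ for every $\rho<\rho_c$. For $d\ge2$, we know of no published quantitative bound that reaches up to $\rho_c$.

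In this paper, we prove sharpness in every dimension. Except in Theorem~\ref{thm:mean}, our hypothesis on the initial configuration $\sigma$ of active particles is that
\begin{equation}\label{eq:hyp}
\sigma\text{ is i.i.d.},\qquad 0<\rho:=\E\sigma(0)<\rho_c,\qquad \E e^{\theta\sigma(0)}<\infty\text{ for some }\theta>0.
\end{equation}
We build the process from the usual stacks of instructions (see Section~\ref{sec:setup}). Let $B_n=\{-n,\dots,n\}^d$. Let $u_V$ be the odometer when particles are frozen outside the finite set $V$, so that $u_V$ depends only on the particles and instructions in $V$. Let $u^+$ be the odometer for $\sigma+\delta_0$. By the abelian property, $u^+-u$ counts the jumps in the avalanche caused by adding an active particle at the origin to the final configuration $\eta$.

\begin{theorem}\label{thm:sharp}
Let $d\ge1$ and $\lambda\in(0,\infty)$, and assume \eqref{eq:hyp}. There are $c,C>0$ such that for all $n$,
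\begin{enumerate}[(a)]
\item $\P\bigl(u(0)\ne u_{B_n}(0)\bigr)\le Ce^{-cn}$;
\item $\P\bigl(u^+(x)\ne u(x)\text{ for some }x\notin B_n\bigr)\le Ce^{-cn}$.
\end{enumerate}
\end{theorem}

The order of decay in (b) is optimal, since the added particle may walk straight out of $B_n$. The main content of the theorem is the case $d\ge2$. On $\Z$, a site that is never visited cuts the system in two. In higher dimensions the visited sites can percolate below $\rho_c$ (for large $\lambda$ the initially occupied sites may already do so), and bounding the size of the odometer does not bound its range of dependence. Theorem~\ref{thm:sharp} has the following consequences.

\begin{corollary}\label{cor:main}
Assume \eqref{eq:hyp}.
\begin{enumerate}[(a)]
\item If $f$ and $f'$ are functions, bounded by $1$, of the restrictions of $(u,\eta)$ to finite sets $S$ and $S'$ at distance $n$, then $|\mathrm{Cov}(f,f')|\le C(|S|+|S'|)e^{-cn}$.
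\item For i.i.d.-$\mathrm{Bernoulli}(\rho)$ initial configurations, $\E f$ and $\E u(0)$ are infinitely differentiable functions of $\rho\in(0,\rho_c)$.
\item The probability that the origin holds an active particle at some time after $t$ is at most $C\exp(-ct^{1/(d+2)})$.
\end{enumerate}
\end{corollary}

On the way to Theorem~\ref{thm:sharp}, we determine the tail of the odometer up to the constant in the exponent. Set
\[
g(R)=R\ \text{ if }d=1,\qquad g(R)=\log(R+1)\ \text{ if }d=2,\qquad g(R)=1\ \text{ if }d\ge3.
\]

\begin{theorem}\label{thm:tail}
Assume \eqref{eq:hyp}. There are $c,C>0$ such that for all $n\ge1$,
\[
\exp\bigl(-Cn/g(\sqrt n)\bigr)\le\P\bigl(u(0)\ge n\bigr)\le C\exp\bigl(-cn/g(\sqrt n)\bigr).
\]
\end{theorem}

The exponent thus has order $\sqrt n$ for $d=1$, order $n/\log n$ for $d=2$, and order $n$ for $d\ge3$. The first case is the theorem of \cite{JR}, which we obtain without their layer percolation.

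Rolla asked under what conditions the odometer has finite expectation \cite[p.~517]{Rolla}. We answer this for all subcritical i.i.d.\ configurations.

\begin{theorem}\label{thm:mean}
Let $\sigma$ be i.i.d.\ with mean $\rho<\rho_c$. Then $\E u(0)<\infty$ if and only if $\E\sigma(0)^{1+2/d}<\infty$.
\end{theorem}

Johnson and Richey tentatively conjectured that on $\Z$ the condition is finite variance. Theorem~\ref{thm:mean} shows that this is the right condition in dimension two, while on $\Z$ a third moment is needed.

The closest relative of our results is the work of Bou-Rabee and Panagiotis \cite{BP} on the parking model of \cite{DGJLS}, which resembles ARW with $\lambda=\infty$. They prove stretched-exponential settling at all subcritical densities. In parking, a settled particle never moves again, and adding one particle changes the final state at one site only. Both properties fail for ARW at finite $\lambda$.

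Our proofs use several earlier ideas. The comparison with parking in Section~\ref{sec:parking} is a block version of the weak stabilization of Stauffer and Taggi \cite{StT}. Levine and Silvestri \cite{LS} used a related comparison for a point source on $\Z$. We analyze parking with the ghost walks of Lawler, Bramson, and Griffeath \cite{LBG}. The identity in Lemma~\ref{lem:response}(a) rests on the fact that a particle at a site that will be visited anyway may as well be awake, called the preemptive abelian property in \cite{HJJM}. Lemma~\ref{lem:response}(b) is a local modification in the spirit of \cite{AG}, and we combine the two by Widman's hole-filling iteration \cite{Widman}.

\subsection{Notation}
We write $|x|$ for the sup norm on $\Z^d$, and $B(x,R)=\{y:|y-x|\le R\}$ and $B_R=B(0,R)$. The outer vertex boundary of a set $A$ is $\partial A$. Paths are nearest-neighbor paths. The number of particles in a configuration $\xi$ is $|\xi|$. We set $p=\lambda/(1+\lambda)$ and $q=1-p$, and $\Delta f(x)=\frac1{2d}\sum_{y\sim x}f(y)-f(x)$.

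Constants $c,C>0$ may change from line to line. They depend on $d$, $\lambda$, and the law of $\sigma(0)$. In our upper bounds under \eqref{eq:hyp}, they can be chosen uniformly over all laws stochastically dominated by a fixed law satisfying \eqref{eq:hyp}.

\section{Setup}\label{sec:setup}

We use the sitewise representation \cite[Section~2]{Rolla}, in which every site has an i.i.d.\ stack of jump and sleep instructions. It is convenient to index the stack by jumps. For $k\ge1$, the \emph{direction} $e_x(k)$ is the target of the $k$th jump instruction at $x$. For $k\ge0$, the \emph{mark} $\omega_x(k)$ is $1$ if a sleep instruction lies between the $k$th and $(k+1)$th jump instructions (before the first, if $k=0$), and is $0$ otherwise. The directions are uniform neighbors, the marks are $\mathrm{Bernoulli}(p)$, and all are independent.

An \emph{odometer} is a function $v\colon\Z^d\to\Z_{\ge0}$. Given an initial configuration $\sigma$, which we also call the \emph{input}, $v$ leaves
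\[
N_v(x)=\sigma(x)-v(x)+\sum_{y\sim x}\#\{k\le v(y):e_y(k)=x\}
\]
particles at $x$. We say that $v$ is \emph{stable} at $x$ if $N_v(x)\le\omega_x(v(x))$, allowing negative values of $N_v(x)$. To \emph{topple} $x$ is to increase $v(x)$ by one, and this is \emph{legal} if $v$ is not stable at $x$.

For finite $V$, start from $v=0$ and make legal topplings in $V$ for as long as possible. Almost surely this ends, at an odometer $u_V$ that does not depend on the order of topplings. The \emph{least-action principle} says that $u_V\le v$ for every $v$ that is stable on $V$. Indeed, an odometer that is at most $v$ and agrees with $v$ at $x\in V$ is stable at $x$, so legal topplings never pass $v$. Consequently $u_V$ increases with $V$ and with $\sigma$, and decreases with the marks. We have $u=\lim_{V\uparrow\Z^d}u_V$ and $\eta=N_u$.

All of this remains true if the marks at some sites are replaced by constants. A site whose marks all equal $1$ is a \emph{parking spot}: it keeps its first particle and passes on the others.

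When toppling sequentially, we read a mark only if its site holds exactly one particle. The unread instructions are \emph{fresh}, meaning that they are independent of what has been read and have their original law. We may also \emph{force} topplings that are not legal. By least action, for any finitely supported odometer $w$,
\begin{equation}\label{eq:force}
u_V\le w+u_V',
\end{equation}
where $u_V'$ stabilizes $N_w$ on $V$ using the stacks shifted by $w$.

The odometer $m$ of \cite{Rolla,JR} counts sleep instructions as well as jumps. It equals the position of the $u(x)$th jump instruction in the stack at $x$, plus $\eta(x)$. So $m(0)$ is determined by the input, the stacks, and $u$ on $B_1$, and
\[
\P(u(0)\ge Cn)\le\P(m(0)\ge Cn)\le\P(u(0)\ge n)+e^{-cn}.
\]
Our theorems therefore hold for $m$ as well.

For a box $Q$ and an integer $H$, the \emph{feed of height $H$} consists of the particles sent into $Q$ by the first $H$ jumps of each site of $\partial Q$. Let $u_Q^H$ be the odometer that stabilizes $\sigma$ plus this feed on $Q$. It depends only on the input and the stacks in $Q\cup\partial Q$.

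\begin{lemma}\label{lem:compare}
Let $V$ be finite.
\begin{enumerate}[(a)]
\item If $u_V\le H$ on $\partial Q$, then $u_V\le u_Q^H$ on $Q$. The same holds with $u$ in place of $u_V$.
\item If $v\le u_V$ is stable on a set $W$, then every connected component of $\{u_V>v\}$ contains a site outside $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $v$ equal $\min(u_V,u_Q^H)$ on $Q$ and $u_V$ elsewhere. At each $x\in V$, it agrees with one of the two odometers, and $x$ receives no more particles under $v$ than under that odometer. So $v$ is stable on $V$, and $v\ge u_V$. For (b), if a component lay in $W$, then lowering $u_V$ to $v$ on that component would give a smaller odometer stable on $V$.
\end{proof}

A site is \emph{visited} by an odometer if it starts with a particle or receives one. The next lemma is from \cite{StT}.

\begin{lemma}\label{lem:sleep}
For any fixed input and $x\in V$, we have $\P(N_{u_V}(x)=1)\ge p\,\P(u_V\text{ visits }x)$.
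\end{lemma}
\begin{proof}
Stabilize with $x$ made a parking spot, obtaining $v$. If $v$ does not visit $x$, then $u_V=v$. Otherwise $N_v(x)=1$. In that case the fresh mark $\omega_x(v(x))$ equals $1$ with probability $p$, and then again $u_V=v$.
\end{proof}

Finally, let $X$ be a simple random walk, let $\tau$ be its exit time from the box under discussion, and let $G(x,y)$ be its expected number of visits to $y$ before $\tau$ when started at $x$. On $B_R$ we have
\[
R^2\le\E_0\tau,\qquad \max_x\E_x\tau\le4dR^2,\qquad cg(R)\le G(0,0)\le\max G\le Cg(R).
\]
If $S$ is a sum of independent nonnegative variables $Z$ with $\E Z^k\le k!\,\gamma^{k-1}\E Z$ for all $k$, then Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\P\bigl(|S-\E S|\ge t\bigr)\le2\exp\Bigl(-\frac{t^2}{4\gamma\,\E S+2\gamma t}\Bigr).
\end{equation}
This applies with $\gamma=Cg(R)$ to the numbers of visits to a given site by independent walks stopped on leaving $B_R$. By symmetry of $G$, if the particles of a feed of height $H$ walk until they leave $Q$, then each site of $Q$ gets $H$ visits on average.

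\section{Proofs}

We first bound the odometer. When a large subcritical block is stabilized, few particles leave it. If we give that many particles to the block's neighbors in advance, we can treat the block as a set of parking spots. This bounds ARW by a parking process with more spots than particles. It follows that the odometer at the center of a box is very likely to be smaller, by a constant factor, than a suitable bound imposed on the boundary. Iterating over scales gives the upper bound in Theorem~\ref{thm:tail}, and later the one in Theorem~\ref{thm:mean}.

For Theorem~\ref{thm:sharp}, we study the mean effect $F(z)$ at the origin of one more particle at $z$. The function $F$ is harmonic apart from a killing term, which comes from the event that $z$ is never visited. We show that unvisited sites are plentiful enough for this term to make $F$ decay faster than any power. A Peierls argument then upgrades the decay to exponential.

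\subsection{Comparison with parking}\label{sec:parking}

The following lemma is the only place where we use the definition of $\rho_c$. Let $D=\{1,\dots,L\}^d$.

\begin{lemma}\label{lem:block}
Let $\rho_1<\rho_c$ and $\delta>0$. For all large $L$, there are an integer $K$ with $K|\partial D|\le\delta L^d$ and a configuration $\xi\in\{0,1\}^D$ with $|\xi|\ge\rho_1L^d$ such that, with probability at least $1-\delta$, stabilizing $\xi$ on $D$ sends at most $K$ particles to each site of $\partial D$.
\end{lemma}
\begin{proof}
Take $\xi$ to be i.i.d.\ Bernoulli with parameter in $(\rho_1,\rho_c)$, so that its odometer $u$ on $\Z^d$ is a.s.\ finite. Let $S=\sum_{x\in D}u_D(x)$. Forcing all particles to walk out of $D$ bounds $u_D(x)$ by a sum of independent visit counts, whose second moment is at most $CL^4$. Since also $u_D\le u$, Cauchy--Schwarz gives
\[
\E u_D(x)\le M+CL^2\,\P(u(0)>M)^{1/2}\qquad\text{for every }M.
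\]
Hence $\E S=o(L^{d+2})$.

We turn this into a bound at each boundary site. Fix $\epsilon>0$ and let $T=\lceil\epsilon L^2\rceil$. Given $y\in\partial D$ with neighbor $y'\in D$, define
\[
\varphi(x)=\frac1T\sum_{t=T}^{2T-1}\P_x(\tau\le t,\ X_\tau=y),\qquad x\in D\cup\partial D.
\]
Then $\varphi(y)=1$. By reversibility,
\[
\sum_{x\in D}\P_x(\tau=t+1,\ X_\tau=y)=\frac1{2d}\P_{y'}(\tau>t).
\]
The gambler's ruin bounds $\P_{y'}(\tau>t)\le C(t+1)^{-1/2}$ and $\E_{y'}\tau\le dL$ therefore give $\sum_{x\in D}\varphi(x)\le C\sqrt T$ and $\sum_{x\in D}\P_x(X_\tau=y)\le CL$. The law of $X_T$ has atoms of size at most $CT^{-d/2}$, so the Markov property at time $T$ shows that for $x\in D$,
\[
0\le\Delta\varphi(x)=\frac1T\,\P_x(T<\tau\le2T,\ X_\tau=y)\le CT^{-1-d/2}L.
\]

Now stabilize $\xi$ one toppling at a time, and consider the product over all particles of $1+\varphi(\text{position})$. A jump from $x$ multiplies it by a factor with conditional mean $1+\Delta\varphi(x)/(1+\varphi(x))\le e^{\Delta\varphi(x)}$. So the product times $\exp(-\sum_xv(x)\Delta\varphi(x))$, where $v$ is the current odometer, is a nonnegative supermartingale. It starts at most at $e^{C\sqrt T}$. If $O_y$ particles end at $y$, its final value is at least $2^{O_y}\exp(-CT^{-1-d/2}LS)$. By Markov's inequality and a union bound, with probability tending to one,
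\[
\max_{y\in\partial D}O_y\le C\bigl(\sqrt T+T^{-1-d/2}LS+\sqrt L\bigr)\le C'\sqrt\epsilon\,L,
\]
where $C'$ does not depend on $\epsilon$. Choose $\epsilon$ with $2dC'\sqrt\epsilon\le\delta$, and let $K=\lfloor C'\sqrt\epsilon L\rfloor$. Since $|\xi|\ge\rho_1L^d$ with probability tending to one, some realization of $\xi$ has the required properties.
\end{proof}

Fix such $L$, $K$, and $\xi$, and consider the following \emph{trial}. Using fresh stacks, stabilize $\xi$ on $D$, and declare success if no site of $\partial D$ receives more than $K$ particles. Then force topplings until $D$ is empty, and let $O$ be the resulting configuration of $|\xi|$ particles on $\partial D$. Set
\[
(\zeta,\psi)=\begin{cases}(\xi,\ K\one_{\partial D})&\text{on success,}\\ (0,\ K\one_{\partial D}+O)&\text{on failure.}\end{cases}
\]
Then
\begin{equation}\label{eq:net}
\E\bigl[|\zeta|-|\psi|\bigr]\ge(1-2\delta)|\xi|-\delta L^d\ge(\rho_1-3\delta)L^d.
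\end{equation}
To \emph{replace} $D$ means to sample $(\zeta,\psi)$ independently of everything else, set all marks at each $x\in D$ equal to $\zeta(x)$, and add $\psi$ to the input.

\begin{lemma}\label{lem:replace}
Let $V\supseteq D\cup\partial D$ be finite. Condition on the input $\sigma$ and on all stacks outside $D$, whose marks may have been replaced by constants. Then replacing $D$ stochastically increases the restriction of $u_V$ to $V\setminus D$.
\end{lemma}
\begin{proof}
Let $v$ stabilize $\sigma+K\one_{\partial D}$ on $V$ when the marks on $D$ are the constants $\xi$, and let $N$ be the configuration it leaves. Then $0\le N\le\xi$ on $D$. Computing $v$ reads no marks in $D$, so the stacks in $D$ shifted by $v$ are fresh. Use them to run the trial. Given $v$, its outcome has the same law as the independent outcome used to replace $D$, so it suffices to compare the two systems for each outcome.

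Suppose the trial succeeds, and let $w$ be its odometer stabilizing $\xi$. We claim that $v+w$ is stable on $V$ in the original system. On $D$ this holds because $N\le\xi$. At each site of $\partial D$, the odometer $w$ brings at most $K$ particles, and $v$ is stable there with $K$ extra particles. Elsewhere nothing changes. Hence $u_V\le v$ off $D$, and $v$ is the odometer of the replaced system on success.

Suppose the trial fails, and let $w$ be its odometer emptying $D$. In the original system, $v+w$ leaves at most the configuration $N'$ that equals $0$ on $D$ and $N+O$ off $D$. By \eqref{eq:force} and monotonicity, $u_V\le v+v'$ off $D$. Here $v'$ stabilizes $N'$ using zero marks and fresh directions in $D$, and the stacks shifted by $v$ outside $D$.

In the replaced system with this outcome, the topplings of $v$ are still legal, because the input is larger and the marks are smaller. They leave a configuration that is at least $N'$, with zero marks and fresh directions in $D$ and the same shifted stacks outside $D$. So the odometer of the replaced system stochastically dominates $v+v'$.
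\end{proof}

From now on, let $\kappa=12d$.

\begin{proposition}\label{prop:contract}
For each $\rho_0<\rho_c$ there are $c_0\in(0,1)$ and $c,C>0$ with the following property. If $\sigma$ is a deterministic input on $B_R$ with $\sum_yG(0,y)\sigma(y)\le\rho_0\,\E_0\tau$, then
\[
\P\Bigl(u_{B_R}^{\kappa R^2}(0)>(\kappa-c_0)R^2\Bigr)\le Ce^{-cR^2/g(R)}.
\]
\end{proposition}
\begin{proof}
Let $Q=B_R$ and $H=\kappa R^2$. Choose $\rho_1$, $\delta$, and $L$ so that $\rho_*:=(\rho_1-3\delta)(L/(L+1))^d$ exceeds $\rho_0$, and let $c_0=(\rho_*-\rho_0)/3$. Constants may now depend on $L$, and we may assume that $R$ is large. In this proof, an event is \emph{likely} if it fails with probability at most $Ce^{-cR^2/g(R)}$.

Replace, one at a time, each translate $D+(L+1)z$, $z\in\Z^d$, that lies in $Q$ together with its boundary. Then set all remaining marks to $0$. No translate contains the origin, so by Lemma~\ref{lem:replace} the odometer at the origin stochastically increases. Let $\zeta$ and $\psi$ now denote the sums over the replaced blocks. The new system has parking spots $\zeta$, and its particles are $\sigma$, $\psi$, and the feed.

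We claim that it is likely that
\begin{equation}\label{eq:env}
\sum_yG(0,y)\bigl(\zeta(y)-\psi(y)\bigr)\ge(\rho_*-c_0)\,\E_0\tau.
\end{equation}
Had we replaced all translates in $\Z^d$, the mean of $\zeta-\psi$ would be a periodic function, with average at least $\rho_*$ by \eqref{eq:net}. A periodic function minus its average equals $\Delta\chi$ for some periodic $\chi$, and
\[
\sum_yG(0,y)\Delta\chi(y)=\E_0\chi(X_\tau)-\chi(0)=O(1).
\]
The omitted translates affect only sites within distance $L+2$ of $\partial Q$, where the walk spends expected time $O(1)$. So the left side of \eqref{eq:env} has mean at least $\rho_*\E_0\tau-O(1)$. The blocks make independent bounded contributions, and the squares of the bounds sum to at most $C\sum_yG(0,y)^2\le Cg(R)R^2$. Hoeffding's inequality proves the claim.

Condition on $\zeta$ and $\psi$ satisfying \eqref{eq:env}. Release the particles one at a time, each walking until it finds a free spot or leaves $Q$. Continue the path of each parked particle by a \emph{ghost} walk until it leaves $Q$, and also start a ghost from each spot that stays free. Let $M(x)$ count the visits to $x$ by the continued paths of all particles, and let $\Gamma(x)$ count the visits by all ghosts. Each of these is a sum of independent visit counts.

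The parking odometer $v$ satisfies $v\ge M-\Gamma$, with equality if all spots are filled. A spot from which some particle jumps is filled. Therefore $v=M-\Gamma$ on the event that $M>\Gamma$ throughout $Q$. The feed alone contributes $12dR^2$ to $\E M(x)$, while $\E\Gamma(x)\le4dR^2$. So this event is likely, by \eqref{eq:bern} and a union bound. Finally, $\E M(0)\le CR^2$, and
\[
\E[M(0)-\Gamma(0)]=H+\sum_yG(0,y)(\sigma+\psi-\zeta)(y)\le H-2c_0R^2.
\]
By \eqref{eq:bern}, it is likely that $M(0)-\Gamma(0)\le H-c_0R^2$.
\end{proof}

\subsection{The tail of the odometer}

Fix $\rho_0\in(\rho,\rho_c)$ and the corresponding $c_0$. Call a pair $(y,R)$ \emph{bad} if
\[
u_{B(y,R)}^{\kappa R^2}(y)>(\kappa-c_0)R^2.
\]
This event depends only on the input and the stacks in $B(y,R+1)$. Under \eqref{eq:hyp}, inequality \eqref{eq:bern} applies to $\sum_zG(0,z)\sigma(z)$ with $\gamma=Cg(R)$. Together with Proposition~\ref{prop:contract}, it gives
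\begin{equation}\label{eq:bad}
\P\bigl((y,R)\text{ is bad}\bigr)\le Ce^{-cR^2/g(R)}.
\end{equation}
The same bound holds for the input $\sigma+\delta_0$, since one particle changes that sum by at most $Cg(R)$.

\begin{lemma}\label{lem:chain}
There is a constant $C_1$ such that the following holds for every input. If $R_0\ge C_1$ and $u_V(x)>\kappa R_0^2$, then some pair $(y,R)$ with
\[
|y-x|\le C_1R\qquad\text{and}\qquad R_0\le R\le C_1(\max u_V)^{1/2}
\]
is bad.
\end{lemma}
\begin{proof}
Let $R_{k+1}=\lfloor R_k\sqrt{\kappa/(\kappa-c_0)}\rfloor$. This sequence grows geometrically if $R_0$ is large. Put $x_0=x$, and suppose that $u_V(x_k)>\kappa R_k^2$, so that $u_V(x_k)>(\kappa-c_0)R_{k+1}^2$. If $(x_k,R_{k+1})$ is not bad, then Lemma~\ref{lem:compare}(a) gives a site $x_{k+1}\in\partial B(x_k,R_{k+1})$ with $u_V(x_{k+1})>\kappa R_{k+1}^2$. As $u_V$ is bounded, we eventually reach a bad pair $(x_k,R_{k+1})$. It satisfies $|x_k-x|\le\sum_{j\le k}(R_j+1)\le CR_{k+1}$ and $\kappa R_k^2<\max u_V$.
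\end{proof}

Letting $V\uparrow\Z^d$, we see that for any translation-invariant input and any $R_0\ge C_1$,
\begin{equation}\label{eq:union}
\P\bigl(u(0)>\kappa R_0^2\bigr)\le C\sum_{R\ge R_0}R^d\,\P\bigl((0,R)\text{ is bad}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
The upper bound follows from \eqref{eq:bad} and \eqref{eq:union}.

For the lower bound, let $R=\lceil n^{1/(2d)}\rceil$ and $y=(R+1,0,\dots,0)$. With probability at least $e^{-CR^d}$, we have $\sigma\ge1$ on $B_R\cup\{y\}$, the mark $\omega_y(0)$ is $0$, and $e_y(1)\in B_R$. We can then legally move a particle from $y$ into $B_R$. While in $B_R$ it always shares its site, so we can keep moving it legally. It heads straight to the origin with probability $(2d)^{-R}$. It then jumps from the origin at least $n$ times before leaving $B_R$ with probability $(1-1/G(0,0))^{n-1}\ge e^{-Cn/g(R)}$. Both $R^d$ and $n/g(R)$ are at most $Cn/g(\sqrt n)$.
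\end{proof}

\subsection{Unvisited sites}

Let $h(r)=\lceil r^{3/2}\rceil$, and abbreviate
\[
U_{z,r}=u_{B(z,r)}^{h(r)},\qquad U_r=U_{0,r}.
\]
This feed is much higher than the true odometer is likely to be, but it is too low to raise the odometer deep inside the box by much. Let $\beta=9/10$ if $d\ge2$ and $\beta=1/4$ if $d=1$.

\begin{lemma}\label{lem:fed}
For $x\in B_{r/2}$ and $n\le h(r)$, we have $\P(U_r(x)>n)\le Ce^{-n^\beta}$.
\end{lemma}
\begin{proof}
We may assume that $n$, and hence $r$, is large. Force the particles of the feed to walk out of $B_r$. By \eqref{eq:force}, $U_r\le w+u'$, where $w(z)$ is a sum of independent visit counts with mean $h(r)$ and $u'$ is distributed as $u_{B_r}$. By \eqref{eq:bern} and Theorem~\ref{thm:tail}, we have $\max U_r\le3h(r)$ except with probability $Ce^{-h(r)^\beta}$.

On that event, if $U_r(x)>n$, then Lemma~\ref{lem:chain} gives a bad pair $(y,R)$ with $c\sqrt n\le R\le Cr^{3/4}$ and $|y-x|\le C_1R$. The box $B(y,R)$ contains no particle of the feed, so the pair is bad for $\sigma$ itself. Now sum \eqref{eq:bad} over such pairs.
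\end{proof}

It will be essential that the exponent in the next lemma exceeds one when $d\ge2$.

\begin{lemma}\label{lem:unvisited}
There is $\alpha>0$, with $\alpha>1$ if $d\ge2$, such that for all large $r$, all $z\in B_{r/4}$, and all integers $2\le s\le r/5$,
\[
\P\bigl(U_r\text{ visits every site of }B(z,s)\bigr)\le Ce^{-cs^\alpha}.
\]
\end{lemma}
\begin{proof}
Let $a(r)$ be the probability that $U_r$ visits every site of $B_{r/2}$. We first show that $a(r)\le1-c$ for all large $r$.

Let $E$ be the event that $\sigma=0$ on $B_\ell$. It has positive probability because $\rho<1$, and conditioning on it stochastically decreases $U_r$. So by Lemma~\ref{lem:fed}, given $E$, we have $U_r\le\sqrt\ell$ on $\partial B_\ell$ with probability tending to one as $\ell\to\infty$, uniformly in $r\ge2\ell+2$. In that case at most $C\ell^{d-1/2}$ particles enter $B_\ell$. Thus the expected number of particles left in $B_\ell$, given $E$, is $o(\ell^d)$. By Lemma~\ref{lem:sleep}, so is the expected number of visited sites. For a large fixed $\ell$, we get $a(r)\le1-\P(E)/2$.

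Next, suppose that $B(z,s+1)\subseteq B_{r/2}$ and that $U_r\le h(s)$ on $\partial B(z,s)$. Then $U_r\le U_{z,s}$ on $B(z,s)$ by Lemma~\ref{lem:compare}(a). Hence
\begin{equation}\label{eq:inherit}
\text{every site of $B(z,s/2)$ visited by $U_r$ is visited by $U_{z,s}$.}
\end{equation}
Take $s=\lfloor r^{5/6}\rfloor$. There are at least $cr^{d/6}$ disjoint boxes $B(z,s+1)$ in $B_{r/2}$, and the corresponding systems $U_{z,s}$ are independent. By \eqref{eq:inherit} and Lemma~\ref{lem:fed},
\[
a(r)\le Cr^d\exp\bigl(-cr^{5\beta/4}\bigr)+a(s)^{cr^{d/6}}.
\]
For $d=1$, this gives $a(r)\le C\exp(-cr^{\alpha})$ with $\alpha=1/6$. For $d\ge2$, we have $5\beta/4=9/8$. So a bound $a(r)\le\exp(-cr^{\alpha'})$ for large $r$ implies one of the same form with $\alpha'$ replaced by $\min(\frac{11}{10},\frac13+\frac56\alpha')$. Starting from $\alpha'=0$, four steps give $\frac13$, $\frac{11}{18}$, $\frac{91}{108}$, and $\alpha=\frac{671}{648}>1$.

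Finally, by \eqref{eq:inherit} and Lemma~\ref{lem:fed}, the probability in the statement is at most $Cs^d\exp(-s^{3\beta/2})+a(s)$, and $3\beta/2>\alpha$.
\end{proof}

\subsection{Exponential decay}

Let $Q=B_r$, and fix an increasing function from $\Z_{\ge0}$ to $[0,1]$. For an input $\pi$, let $Y(\pi)$ be this function evaluated at the origin's odometer when $\pi$ is stabilized on $Q$. Let $\pi$ be random and independent of the stacks in $Q$, and let $A_z$ be the event that its stabilization does not visit $z$. For $z\in Q$, define
\[
F(z)=\E\bigl[Y(\pi+\delta_z)-Y(\pi)\bigr],\qquad F_0(z)=\E\bigl[Y(\pi+\delta_z)-Y(\pi);\,A_z\bigr],
\]
and set $F=0$ off $Q$. Both functions take values in $[0,1]$.

\begin{lemma}\label{lem:response}\leavevmode
\begin{enumerate}[(a)]
\item For $z\in Q\setminus\{0\}$, we have $\Delta F(z)=\lambda F_0(z)$.
\item If $B(z,s)\subseteq Q\setminus\{0\}$, then
\[
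F(z)\le(2d/q)^{ds}\sum_{w\in B(z,s)}F_0(w)+\P\bigl(\text{every site of $B(z,s)$ is visited}\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $i\in\{0,1\}$, let $Y_i$ be the value of $Y(\pi+\delta_z)$ when $\omega_z(0)$ is set to $i$. If $\omega_z(0)=0$, we may begin by toppling $z$. This moves the added particle to a uniform neighbor and leaves fresh stacks. Since $z\ne0$,
\[
\E Y_0-\E Y(\pi)=F(z)+\Delta F(z).
\]
Also $F(z)=q\,\E Y_0+p\,\E Y_1-\E Y(\pi)$. Therefore $\Delta F(z)=p\,\E[Y_0-Y_1]$.

The event $A_z$, and the odometer of $\pi$ on that event, do not depend on $\omega_z(0)$. On $A_z$, the added particle sleeps undisturbed when $\omega_z(0)=1$, so $Y_1=Y(\pi)$. Off $A_z$, a second particle is at $z$ or reaches it, so $z$ topples whatever the value of $\omega_z(0)$, and $Y_1=Y_0$. Hence
\[
F_0(z)=q\,\E[Y_0-Y(\pi);A_z]=q\,\E[Y_0-Y_1].
\]
This proves (a), since $p/q=\lambda$.

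(b) Let $\mathcal F$ be generated by $\pi$ and the instructions read in stabilizing it. Given $\mathcal F$, the current mark is $1$ at each site holding a particle, and all other remaining instructions are fresh. Let
\[
I(w)=\E\bigl[Y(\pi+\delta_w)-Y(\pi)\mid\mathcal F\bigr]\in[0,1].
\]
Suppose $w$ and $w'$ are neighbors in $B(z,s)$, and add a particle at $w$ to the stabilized configuration. With conditional probability at least $q/2d$, toppling $w$ is legal and sends a particle to $w'$. We are then in the same situation as if we had added the particle at $w'$, except that the current mark at $w$ is fresh where before it may have been $1$. By monotonicity in the marks, $I(w)\ge(q/2d)I(w')$.

It follows that $I(z)\le(2d/q)^{ds}I(w)$ for all $w\in B(z,s)$. Hence
\[
I(z)\le(2d/q)^{ds}\sum_{w\in B(z,s)}I(w)\one_{A_w}+\one\{\text{every site of $B(z,s)$ is visited}\}.
\]
Each $A_w$ lies in $\mathcal F$, so taking expectations proves (b).
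\end{proof}

\begin{proposition}\label{prop:local}
For every $b>0$, we have $\P\bigl(U_r(0)\ne u_{B_r}(0)\bigr)\le r^{-b}$ for all large $r$.
\end{proposition}
\begin{proof}
Call a quantity \emph{negligible} if it decays faster than every power of $r$.

If $d=1$, then Lemma~\ref{lem:unvisited} shows that, except with negligible probability, $U_r$ leaves a site unvisited on each side of the origin. The component of the origin in $\{U_r>u_{B_r}\}$, if there is one, then lies in $B_{r-1}$. But $u_{B_r}$ is stable on $B_{r-1}$ even with the feed present, so Lemma~\ref{lem:compare}(b) gives $U_r(0)=u_{B_r}(0)$.

Now let $d\ge2$, and define $Y$ from the function $k\mapsto\min(k/h(r),1)$. Let $\pi_j$ be $\sigma$ plus the particles brought by the first $j$ of the $j_*=h(r)|\partial Q|$ jumps that make up the feed, taken in a fixed order. Then
\[
\P\bigl(U_r(0)\ne u_{B_r}(0)\bigr)\le\P\bigl(U_r(0)>h(r)\bigr)+h(r)\sum_{j<j_*}\E\bigl[Y(\pi_{j+1})-Y(\pi_j)\bigr].
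\]
The first term is negligible by Lemma~\ref{lem:fed}. Fix $j$, and define $F$ using $\pi=\pi_j$. A jump from $y\in\partial Q$ lands on its neighbor $y'\in Q$ with probability $1/2d$. So the $j$th summand is at most
\[
\Phi:=\frac1{2d}\sum_{y\in\partial Q}F(y'),
\]
and it suffices to show that $\Phi$ is negligible, uniformly in $j$.

For $0\le k<r$, define
\[
J(k)=\Phi+\sum_{z\in Q\setminus B_k}\Delta F(z).
\]
By Lemma~\ref{lem:response}(a), $J$ is nonincreasing and $J\ge\Phi$. Summation by parts gives
\[
J(k)=\frac1{2d}\sum_{\substack{z\in B_k,\ z'\notin B_k\\ z\sim z'}}\bigl(F(z)-F(z')\bigr)\le\sum_{|z|=k}F(z).
\]
In particular, $J(0)\le1$.

Let $s=\lfloor c_1\log r\rfloor$, with $c_1>0$ small enough that
\[
\Lambda:=\lambda^{-1}(2s+1)^d(2d/q)^{ds}\le\sqrt r
\]
for large $r$. Every site visited in stabilizing $\pi_j$ is visited by $U_r$. So for $s<k\le r/4$, Lemmas~\ref{lem:response} and~\ref{lem:unvisited} give
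\[
J(k+s)\le J(k)\le\Lambda\sum_{k-s\le|w|\le k+s}\Delta F(w)+\epsilon=\Lambda\bigl(J(k-s-1)-J(k+s)\bigr)+\epsilon,
\]
where $\epsilon=Cr^d\exp(-cs^\alpha)$. This error is negligible because $\alpha>1$. Rearranging,
\[
J(k+s)-\epsilon\le\frac{\Lambda}{1+\Lambda}\bigl(J(k-s-1)-\epsilon\bigr).
\]
Apply this with $k=s+1,\,3s+2,\,5s+3,\dots$ to obtain
\[
\Phi\le\epsilon+\Bigl(1-\frac1{1+\sqrt r}\Bigr)^{\lfloor r/(8s+4)\rfloor},
\]
which is negligible.
\end{proof}

Given $r$, call a site $x\notin B_r$ \emph{unsettled} if $u^+(x)\ne u_{B(x,r)}(x)$. That is, stabilizing the box of radius $r$ around $x$ fails to produce the final value at $x$.

\begin{proposition}\label{prop:peierls}
If $r$ is large enough, then for all $x$ and $n$, the probability that a path of unsettled sites joins $x$ to a site at distance at least $n$ is at most $e^{-n/r}$.
\end{proposition}
\begin{proof}
In this proof, bad pairs refer to the input $\sigma+\delta_0$, and constants do not depend on $r$. Let $R_0=\lfloor(h(r)/\kappa)^{1/2}\rfloor$. For $t>r+1$, call the box $B(y,t)$ \emph{defective} if $(y,t-1)$ is bad. Call $B(y,r+1)$ defective if $U_{y,r}(y)\ne u_{B(y,r)}(y)$, or if $(y,R)$ is bad for some $R_0\le R\le r$.

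Disjoint boxes are defective independently. Let $p_t$ be the supremum over $y$ of the probability that $B(y,t)$ is defective. By \eqref{eq:bad} and Proposition~\ref{prop:local}, for large $r$,
\begin{equation}\label{eq:pt}
p_{r+1}\le2r^{-2d-1}\qquad\text{and}\qquad p_t\le Ce^{-ct}\quad\text{for }t>r+1.
\end{equation}

Let $z$ be unsettled. If $u^+\le h(r)$ on $\partial B(z,r)$, then Lemma~\ref{lem:compare}(a) gives
\[
u_{B(z,r)}(z)<u^+(z)\le U_{z,r}(z),
\]
so $B(z,r+1)$ is defective. Otherwise, Lemma~\ref{lem:chain} gives a bad pair $(y,R)$ with $R\ge R_0$ and $|y-z|\le r+1+C_1R$. In both cases, $z$ is within distance $(C_1+1)t$ of the center of some defective box $B(y,t)$.

Given a path as in the statement, choose such a box for each of its sites. Go through these boxes in order of decreasing radius, keeping each one that is disjoint from those already kept. With $C_2=C_1+3$, the enlargements $B(y,C_2t)$ of the kept boxes cover the path. So there are disjoint defective boxes $B(y_1,t_1),\dots,B(y_k,t_k)$ such that the first enlargement contains $x$, consecutive enlargements are within distance one, and $n\le3C_2\sum_it_i$.

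Given the radii, there are at most $\prod_iCt_i^{2d}$ choices for the centers. The probability in question is therefore at most
\[
e^{-n/r}\sum_{k\ge1}\Bigl(\sum_{t>r}Ct^{2d}e^{3C_2t/r}p_t\Bigr)^k.
\]
By \eqref{eq:pt}, the inner sum is at most $1/2$ for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix $r$ as in Proposition~\ref{prop:peierls}, and let $n>2r+1$.

If the event in (a) occurs, then $u_V(0)>u_{B_n}(0)$ for some finite $V\supseteq B_n$. By Lemma~\ref{lem:compare}(b), some path from $0$ to the complement of $B_n$ has $u_V>u_{B_n}$ at all of its sites.

If the event in (b) occurs, then $u_V^+(x)>u_V(x)$ for some $x\notin B_n$ and some finite $V\supseteq B_n$, where $u_V^+$ stabilizes $\sigma+\delta_0$ on $V$. The odometer $u_V$ is stable for this input on $V\setminus\{0\}$. So Lemma~\ref{lem:compare}(b) gives a path from $0$ to $x$ along which $u_V^+>u_V$.

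In both cases $u^+>u_{B_n}$ along the path. Each of its sites $z$ with $r<|z|\le n-r$ has $B(z,r)\subseteq B_n$ and is therefore unsettled. By Proposition~\ref{prop:peierls}, such a path exists with probability at most $|\partial B_r|\,e^{-(n-2r-1)/r}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) For each $x\in S\cup S'$, replace $(u(x),\eta(x))$ by the values obtained from stabilizing $B(x,n/3)$. By Theorem~\ref{thm:sharp}(a) at $x$ and its neighbors, this changes nothing except with probability $Ce^{-cn}$. After the replacement, $f$ and $f'$ are independent.

(b) Let $f_n$ be the value of $f$, or of $u(0)$, computed from $u_{B_n}$. By Theorems~\ref{thm:sharp} and~\ref{thm:tail} and Cauchy--Schwarz, $\E|f_{n+1}-f_n|\le Ce^{-cn}$, uniformly for $\rho$ in a compact subset of $(0,\rho_c)$. The difference $f_{n+1}-f_n$ depends on $\sigma$ only through $B_{n+1}$. So the $k$th derivative of its mean is at most $(C|B_{n+1}|)^k\,\E|f_{n+1}-f_n|$ in absolute value, and these bounds are summable in $n$.

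(c) The process on $\Z^d$ is the limit as $N\to\infty$ of the processes started from $\sigma\one_{B_N}$ \cite[Section~11]{Rolla}. So it suffices to bound the latter uniformly in $N\ge n$. They are driven by the stacks and by independent clocks, and a site with an active particle executes its next instruction at rate at least $1$.

Let $m_n$ count all instructions used in stabilizing $B_n$. Until every $x\in B_n$ has executed $m_n(x)$ instructions, the abelian property ensures that some site still short of this number holds an active particle. Given $\sigma$ and the stacks, the time this takes is thus dominated by a sum of $\sum_xm_n(x)$ independent standard exponential variables. By Theorem~\ref{thm:tail}, that time is at most $Cn^{d+2}$ except with probability $Ce^{-cn}$. By Theorem~\ref{thm:sharp}(a), $m_n(0)=m(0)$ except with probability $Ce^{-cn}$, and in that case the origin is never active afterward. Take $n$ of order $t^{1/(d+2)}$.
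\end{proof}

\begin{remark}
Lemma~\ref{lem:block} gives no bound on $L$, so our proof does not say how the correlation length grows as $\rho\uparrow\rho_c$, and it says nothing about $\rho=\rho_c$. We also do not claim that the exponent in Corollary~\ref{cor:main}(c) is optimal. For parking, the exponent of the settling time is $d/(d+2)$ \cite{BP}.
\end{remark}

\subsection{The mean of the odometer}

\begin{proof}[Proof of Theorem~\ref{thm:mean}, necessity]
Label the particles and stabilize $V=B_{2N}$. Each particle performs a stopped simple random walk, so the expected total number of jumps equals the expected sum of the squared Euclidean displacements. Suppose that $y\in B_N$ and $\sigma(y)=k$ with $2\le k\le N$. The particles from $y$ end either at distinct sites of $V$ or outside $V$, so their squared displacements sum to at least $ck^{1+2/d}$. Therefore
\[
|V|\,\E u(0)\ge\sum_{x\in V}\E u_V(x)\ge c\,|B_N|\,\E\bigl[\sigma(0)^{1+2/d};\ 2\le\sigma(0)\le N\bigr].
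\]
Divide by $|V|$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}, sufficiency]
We spread out the large piles and then apply Proposition~\ref{prop:contract}. Let $A$ be a large constant, and let $T_y=\lceil A\sigma(y)^{2/d}\rceil$. Form $\sigma'$ by letting each particle at each site $y$ take $T_y$ independent random walk steps. Let $u'$ be the odometer of $\sigma'$ with independent stacks.

For finite $V$, we can carry out these walks for the particles starting in $V$ by forced topplings. By translation invariance, the expected number of forced topplings at the origin is at most $\E[\sigma(0)T_0]$. So \eqref{eq:force} and monotonicity give, on letting $V\uparrow\Z^d$,
\[
\E u(0)\le\E[\sigma(0)T_0]+\E u'(0).
\]
The first term is finite by assumption. For the second, it is enough to show that for the input $\sigma'$,
\begin{equation}\label{eq:poly}
\P\bigl((0,R)\text{ is bad}\bigr)\le CR^{-d-4},
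\end{equation}
since \eqref{eq:union} then gives $\P(u'(0)>n)\le Cn^{-3/2}$.

Let $\epsilon=(\rho_0-\rho)/3$. Let $G$ and $\tau$ refer to $B_R$, with $G(0,\cdot)=0$ off $B_R$. Given $\sigma$, the mean of $\sum_zG(0,z)\sigma'(z)$ is $\sum_yZ_y$, where
\[
Z_y=\sigma(y)\sum_z\P_y(X_{T_y}=z)\,G(0,z).
\]
The $Z_y$ are independent. For any set $I$ of integers,
\[
\sum_y\E[Z_y;\ \sigma(y)\in I]=\E[\sigma(0);\ \sigma(0)\in I]\ \E_0\tau.
\]
We have two bounds on the terms: $Z_y\le C\sigma(y)g(R)$, and $Z_y\le CA^{-d/2}\,\E_0\tau$. The second holds because the law of $X_T$ has atoms of size at most $CT^{-d/2}$, and its constant does not depend on $A$.

The terms with $\sigma(y)\le\sqrt R$ are at most $CR^{3/2}$ each. By \eqref{eq:bern}, their sum exceeds $(\rho+\epsilon)\E_0\tau$ with probability at most $Ce^{-c\sqrt R}$.

The remaining terms have total mean at most $CR^{-1/d}\,\E_0\tau$, by the moment assumption. A sum of independent variables in $[0,b]$ with total mean $\mu$ exceeds $t$ with probability at most $(e\mu/t)^{t/b}$. So for large $R$, these terms sum to more than $\epsilon\,\E_0\tau$ with probability at most $(CR^{-1/d})^{cA^{d/2}}$. This is $O(R^{-d-4})$ if $A$ is large enough.

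Finally, given $\sigma$, the sum $\sum_zG(0,z)\sigma'(z)$ consists of one independent term in $[0,Cg(R)]$ for each particle. If $\sum_yZ_y\le(\rho+2\epsilon)\E_0\tau$, then by \eqref{eq:bern} this sum exceeds $\rho_0\,\E_0\tau$ with probability at most $Ce^{-cR^2/g(R)}$. Proposition~\ref{prop:contract} now yields \eqref{eq:poly}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation models, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{AG} M. Aizenman and G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, \emph{J. Stat. Phys.} 63 (1991).
\bibitem{AFG} A. Asselah, N. Forien, and A. Gaudilli\`ere, The critical density for activated random walks is always less than 1, \emph{Ann. Probab.} 52 (2024).
\bibitem{BP} A. Bou-Rabee and C. Panagiotis, Sharpness and critical scaling of parking, arXiv:2609.02820.
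\bibitem{DGJLS} M. Damron, J. Gravner, M. Junge, H. Lyu, and D. Sivakoff, Parking on transitive unimodular graphs, \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{DRS} R. Dickman, L. T. Rolla, and V. Sidoravicius, Activated random walkers: facts, conjectures and challenges, \emph{J. Stat. Phys.} 138 (2010).
\bibitem{Forien} N. Forien, A new proof of superadditivity and of the density conjecture for activated random walks on the line, arXiv:2502.02579.
\bibitem{FHJMRR} N. Forien, C. Hoffman, T. Johnson, J. Meisel, J. Richey, and L. T. Rolla, Explosivity in 1-d activated random walk, arXiv:2601.03411.
\bibitem{HJJ} C. Hoffman, T. Johnson, and M. Junge, The density conjecture for activated random walk, arXiv:2406.01731.
\bibitem{HJJM} C. Hoffman, T. Johnson, M. Junge, and J. Meisel, Cutoff for activated random walk, preprint (2025).
\bibitem{JJM} T. Johnson, M. Junge, and J. Meisel, Stationary activated random walk: regularity, heavy tails, and remixing, arXiv:2609.31843.
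\bibitem{JR} T. Johnson and J. Richey, The odometer in subcritical activated random walk, \emph{Electron. Commun. Probab.} 31 (2026), no.~74.
\bibitem{LBG} G. F. Lawler, M. Bramson, and D. Griffeath, Internal diffusion limited aggregation, \emph{Ann. Probab.} 20 (1992).
\bibitem{LS} L. Levine and V. Silvestri, How far do activated random walkers spread from a single source?, \emph{J. Stat. Phys.} 185 (2021).
\bibitem{Men} M. V. Menshikov, Coincidence of critical points in percolation problems, \emph{Soviet Math. Dokl.} 33 (1986).
\bibitem{Rolla} L. T. Rolla, Activated random walks on $\Z^d$, \emph{Probab. Surv.} 17 (2020).
\bibitem{RSZ} L. T. Rolla, V. Sidoravicius, and O. Zindy, Universality and sharpness in activated random walks, \emph{Ann. Henri Poincar\'e} 20 (2019).
\bibitem{SiT} V. Sidoravicius and A. Teixeira, Absorbing-state transition for stochastic sandpiles and activated random walks, \emph{Electron. J. Probab.} 22 (2017).
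\bibitem{StT} A. Stauffer and L. Taggi, Critical density of activated random walks on transitive graphs, \emph{Ann. Probab.} 46 (2018).
\bibitem{Widman} K.-O. Widman, H\"older continuity of solutions of elliptic systems, \emph{Manuscripta Math.} 5 (1971).
\end{thebibliography}

\end{document}
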